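\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\su}{\mathfrak{su}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
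\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\erf}{erf}

\title[Cutoff from orthogonal duality]{Cutoff with Gaussian profile for Markov processes with $\su(1,1)$ symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove total variation cutoff, and compute the limit profile, for the symmetric inclusion process, the Brownian energy process and the Kipnis--Marchioro--Presutti process. The result holds for every value of the shape parameter, on tori and boxes of every dimension, and on all graphs with a polynomial heat kernel bound. For particle systems it depends only on the $\su(1,1)$ symmetry and a spectral gap for two sites. Meixner duality functions describe the part of the density of low degree, and an entropy inequality shows that the rest is negligible.
\end{abstract}

\maketitle

\section{Introduction}
Several basic models of transport have the Lie algebra $\su(1,1)$ as a symmetry \cite{GKRV}. Among them are the symmetric inclusion process (SIP), the Brownian energy process (BEP), the heat conduction model of Kipnis, Marchioro and Presutti (KMP) \cite{KMP}, and the harmonic process \cite{FGK}. They depend on a shape parameter $\al>0$ and have orthogonal polynomials as duality functions \cite{FG,RS}. Groenevelt \cite{G} identified these functions as kernels of unitary intertwiners. Duality reduces an observable of degree $k$ to a system of $k$ particles, so its usual applications, such as \cite{ACR}, concern observables of fixed degree. The distance to equilibrium involves all degrees at once.

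Much is known about the spectral gaps of these processes \cite{KS,KS2,CQS}, but much less about their mixing. Caputo, Labb\'e and Lacoin \cite{CLL} proved cutoff for KMP on a segment when $\al\geq1$, using monotonicity. Pymar and Rivera \cite{PR} bounded the mixing time of the particle version of KMP on general graphs. To our knowledge, cutoff on lattices was open in dimension at least two, for $\al<1$, and for SIP and BEP in every dimension, and no limit profile was known there.

In this paper we settle these cases together. Take a graph with $N$ sites. Let $p_t$ be the heat kernel of one particle and $\la$ its spectral gap, and assume the polynomial bound \eqref{eq:H} below. We show that the worst-case total variation distance $d(t)$ to equilibrium satisfies
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\,\sup_{t\ge0}\Big|d(t)-\erf\sqrt{v(t)/8}\,\Big|=0,\qquad v(t)=\al c\,N\Big(N\max_x p_{2t}(x,x)-1\Big).
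\end{equation}
Here $c=\rho/(\al+\rho)$ for a particle system of density $\rho$ (Theorem \ref{thm:particles}), and $c=1$ for BEP and KMP (Theorem \ref{thm:energy}). In particular there is cutoff at time $\frac1{2\la}\log N$, with a window of order $1/\la$.

The closest results concern the exclusion process, whose symmetry is $\su(2)$. Lacoin \cite{La} found its profile on the circle, and Chen \cite{Ch} did so on higher-dimensional tori. Hermon, Kozma and Salez \cite{HKS} proved cutoff under a heat kernel condition. Quattropani and Sau \cite{QS} had used such a condition for the averaging and binomial splitting processes. Like \cite{Ch,HKS}, we split the density according to degree, and like \cite{Ch} we compare each fixed degree with independent particles. Their control of high degrees rests on negative dependence or on a spectral gap that grows linearly with the degree. Our particles attract each other, and for KMP the gap stays bounded as the degree grows. We use entropy instead. An entropy bound of size $N^{o(1)}$ turns out to be enough to pass from polynomial observables to total variation.

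Section \ref{sec:setup} introduces the processes and collects estimates for the Meixner duality functions. Section \ref{sec:spec} bounds the spectrum in each degree, and Section \ref{sec:ent} contains the entropy inequality. Formula \eqref{eq:main} is proved for particle systems in Section \ref{sec:part}, and for BEP and KMP in Section \ref{sec:energy}.

\subsection{Notations and conventions}
We write $\N=\{0,1,\dots\}$ and $(a)_j=a(a+1)\cdots(a+j-1)$. All limits are for $N\to\infty$, and $N$ is assumed large. The letter $C$ stands for constants independent of $N$, and $a\asymp b$ means $a/C\le b\le Ca$. For a function $g$ on the set of sites, $\bar g$ is its average and $\|g\|^2=\sum_xg_x^2$. Relative entropy is denoted by $\KL$, and $\Ent_\mu f=\mu(f\log f)-\mu(f)\log\mu(f)$.

\section{Markov processes with $\su(1,1)$ symmetry}\label{sec:setup}

\subsection{The graphs}
Let $V$ be a set of $N$ sites with symmetric conductances $\ka_{xy}\ge0$ forming a connected graph. The random walk with jump rates $\ka_{xy}$ has semigroup $Q_t$, kernel $p_t$, spectral gap $\la$ and Dirichlet form $\cD(g)=\sum_{x<y}\ka_{xy}(g_x-g_y)^2$. We consider a sequence of such graphs for which, with fixed $C_0,D\ge1$,
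\begin{equation}\label{eq:H}
\max_x\,p_{s/\la}(x,x)\le \frac{C_0}{N s^{D}},\qquad 0<s\le1.
\end{equation}
Examples are tori and boxes of fixed dimension, and Cayley graphs of bounded degree and moderate growth \cite{DS2}. In all proofs we rescale time so that $\la=1$. We put
\[
\be=\frac1{D+1},\qquad R=N^{\be/8}.
\]

\begin{lemma}\label{lem:one}
For $a\ge1$ the walk has at most $Ca^D$ eigenvalues in $[0,a]$. If $\bar g=0$, then
\begin{gather}
\|Q_sg\|_\infty\le Ce^{-s}N^{-1/2}\|g\|,\qquad s\ge1,\label{eq:sup}\\
\sum_{x\in S}g_x^2\le C\big(|S|/N\big)^{\be}\,\cD(g),\qquad S\subset V.\label{eq:sob}
\end{gather}
\end{lemma}
\begin{proof}
The first claim follows by taking the trace of $Q_{1/a}$. For $s\le1$ we have $\|Q_sg\|_\infty^2\le C_0s^{-D}\|g\|^2/N$, which gives \eqref{eq:sup}. For \eqref{eq:sob}, combine this bound with $\|g-Q_sg\|^2\le s\cD(g)$ and $\|g\|^2\le\cD(g)$, and take $s=(|S|/N)^\be$.
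\end{proof}

\subsection{The particle processes}
Fix $\al>0$ and put $A=\al N$. Let $w_j=(\al)_j/j!\asymp(j+1)^{\al-1}$, and $w(\xi)=\prod_xw_{\xi_x}$ for $\xi\in\N^V$. Let $\Om_k$ be the set of configurations with $k$ particles. The space $\cF_k$ consists of the real functions on $\Om_k$, with inner product $\langle F,G\rangle=\sum_\xi w(\xi)F(\xi)G(\xi)$. The operators
\[
EF(\xi)=\sum_x\xi_xF(\xi-\de_x),\qquad E^*F(\xi)=\sum_x(\al+\xi_x)F(\xi+\de_x)
\]
are adjoint, because
\begin{equation}\label{eq:w}
(\al+\xi_x)w(\xi)=(\xi_x+1)w(\xi+\de_x).
\end{equation}
On $\cF_k$ we have $[E^*,E]=A+2k$. These operators generate a tensor product of discrete series representations of $\su(1,1)$. The parameter called $2k$ in \cite{G} is our $\al$.

By an \emph{$\su(1,1)$ particle process} we mean a process with generator $L=\sum_{x<y}\ka_{xy}L_{x,y}$. Here $L_{x,y}$ is a copy of one fixed Markov generator on $\N^2$ with the following properties.
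\begin{enumerate}[1.]
\item It conserves the number of particles, is symmetric in the two sites, and is reversible for $w$. A single particle jumps at rate $1$.
\item It commutes with the two-site operator $E$.
\item Its spectral gap with $j$ particles is bounded away from zero, uniformly in $j\ge1$.
\end{enumerate}
In SIP a particle jumps from $x$ to $y$ at rate $\ka_{xy}\eta_x(\al+\eta_y)/\al$. In discrete KMP the pair $(\eta_x,\eta_y)$ is resampled at rate $2\ka_{xy}$ from $w$, conditionally on its sum. In the harmonic process $r$ particles jump together at rate $\al\ka_{xy}w_{\eta_x-r}/(rw_{\eta_x})$. All three are $\su(1,1)$ particle processes \cite{GKRV,FGK}.

Let $\cE(F,G)=-\langle F,LG\rangle$ and $\cE(F)=\cE(F,F)$. Let $\Theta_{xy}$ be the conditional expectation, for the weight $w$ on $\Om_k$, given the configuration outside $\{x,y\}$. Property 3 gives
\begin{equation}\label{eq:local}
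\sum_{x<y}\ka_{xy}W_{xy}(F)\le C\cE(F),\qquad W_{xy}(F)=\|F-\Theta_{xy}F\|^2.
\end{equation}

The stationary law on $\Om_k$ is $\pi_k=w/Z_k$, with $Z_k=(A)_k/k!$. We study the process with $m$ particles, where for a fixed $C_1$
\begin{equation}\label{eq:m}
N/C_1\le m\le N^{C_1}.
\end{equation}
We write $\pi=\pi_m$ and
\[
\rho=\frac mN,\qquad \te=\frac\rho\al,\qquad c=\frac{\te}{1+\te},\qquad \si=\sqrt{\te(1+\te)}\asymp\rho .
\]

The space of lowest weight vectors $\cH_k=\cF_k\cap\ker E^*$ is invariant under $L$. For $F\in\cH_k$,
\begin{equation}\label{eq:ladder}
E^*E^jF=j(A+2k+j-1)E^{j-1}F .
\end{equation}
Hence $L^2(\pi)$ is the orthogonal sum of the $L$-invariant spaces $E^{m-k}\cH_k$, $0\le k\le m$. We denote the corresponding projections by $\Pi_k$. For $F\in\cF_k$ the polynomial
\[
P_F(\eta)=\sum_{\xi\in\Om_k}F(\xi)\prod_x\binom{\eta_x}{\xi_x}
\]
equals $E^jF/j!$ on $\Om_{k+j}$. So the range of $\Pi_{\le k}=\Pi_0+\dots+\Pi_k$ consists of the polynomials of degree at most $k$.

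\subsection{Meixner polynomials}
Let $\nu(\eta)=w(\eta)c^{|\eta|}(1-c)^A$ be the product measure of density $\rho$, where $|\eta|=\sum_x\eta_x$. We normalize the Meixner polynomials by
\begin{equation}\label{eq:q}
q_j(n)=w_j(-\sqrt c)^jM_j(n;\al,c)=\sum_{i=0}^j\binom ni\si^{-i}(-\sqrt c)^{j-i}\frac{(\al+i)_{j-i}}{(j-i)!}.
\end{equation}
The polynomials $\hat q_j=q_j/\sqrt{w_j}$ are orthonormal for the marginal of $\nu$ \cite{KLS}, and
\begin{equation}\label{eq:gen}
\sum_jq_j(n)z^j=(1+z\sqrt c)^{-\al}\Big(1+\frac{z}{\si(1+z\sqrt c)}\Big)^n.
\end{equation}
For $\xi\in\Om_k$ put $M^\eta_k(\xi)=\prod_xq_{\xi_x}(\eta_x)/w_{\xi_x}$, and for $F\in\cF_k$ put
\[
(\La F)(\eta)=\langle F,M_k^\eta\rangle .
\]
Up to normalization, $\La:\bigoplus_k\cF_k\to L^2(\nu)$ is the unitary intertwiner of \cite[\S4.1]{G}. We need to know how it behaves on the single set $\Om_m$.

\begin{lemma}\label{lem:meixner}
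\begin{enumerate}[1.]
\item For $k\le2R$, the map $\La:\cH_k\to L^2(\pi)$ commutes with $L$. It is $1+o(1)$ times an isometry onto the range of $\Pi_k$, uniformly in $k$.
\item For $k\le 2R$ and $F\in\cH_k$ we have $\|\La F\|_{L^4(\pi)}\le C^k\|F\|$.
\item For $0\le z\le1/C$ we have $\sum_kz^k\|M_k^\eta\|^2\le\exp\big(Cz\sum_x(1+\eta_x^2/\rho^2)\big)$.
\item Every polynomial $P$ of degree at most $k$ satisfies $\|P\|_{L^2(\pi)}\le C_k\|P\|_{L^2(\nu)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. By \eqref{eq:q}, $\La F=\sum_l\si^{l-k}(-\sqrt c)^lP_{(E^*)^lF}/l!$. For $F\in\cH_k$ this is $\si^{-k}P_F$. By \eqref{eq:ladder},
\[
\pi(P_F^2)=\frac{(m-k+1)_k(A+m)_k}{(A)_{2k}}\|F\|^2=\si^{2k}\big(1+O(k^2/N)\big)\|F\|^2 .
\]

2. Put $y=n/\si$. Formula \eqref{eq:q} gives
\begin{equation}\label{eq:qbound}
|\hat q_j(n)|\le C^j\sum_{i\le j}y^i/i! .
\end{equation}
Under $\nu$ the variable $y$ has a bounded exponential moment, so $\|\hat q_j\|_{L^4(\nu)}\le C^j$. A function $h$ of mean zero satisfies $\nu((a_0+h)^4)\le(a_0^2+4\|h\|_{L^4(\nu)}^2)^2$. Therefore $\hat q_j\mapsto z^j\hat q_j$ is a contraction from $L^2$ to $L^4$ for a small constant $z>0$. Such contractions tensorize, by Minkowski's inequality, so $\|\La F\|_{L^4(\nu)}\le z^{-k}\|F\|$.

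If $\eta$ has law $\pi_j$ and $x$ is chosen with probability $(\al+\eta_x)/(A+j)$, then $\eta+\de_x$ has law $\pi_{j+1}$. By \eqref{eq:ladder}, the conditional mean of $P_F(\eta+\de_x)$ is $(1+\frac k{A+j})P_F(\eta)$. So $\pi_j(P_F^4)$ increases with $j$. As $\nu(|\eta|\ge m)\to\frac12$, we get $\pi(P_F^4)\le3\nu(P_F^4)$.

3. The left side equals $\prod_x\sum_j\hat q_j(\eta_x)^2z^j$. By \eqref{eq:qbound}, $\hat q_j^2\le C^j\sum_{i\le j}y^{2i}/i!$. Each factor is thus at most $(1-Cz)^{-1}e^{Czy^2}$.

4. The map $j\mapsto\pi_j(P^2)$ is a polynomial of degree at most $2k$, nonnegative on $\N$. Its mean at $j=|\eta|$ under $\nu$ is $\nu(P^2)$. The variable $(|\eta|-m)/(\si\sqrt A)$ converges, with all its moments, to a standard Gaussian. The claim follows since all norms on one-variable polynomials of degree at most $2k$ are equivalent.
\end{proof}

\section{The spectrum on lowest weight vectors}\label{sec:spec}
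Let $\ga_k$ be the smallest eigenvalue of $-L$ on $\cH_k$. We need a sharp lower bound for $k\le 2R$ and a rough one for all larger $k$. The constants in this section do not depend on $k\le m$.

\subsection{Comparison with the harmonic process}
For $F\in\cF_k$ let
\[
T_{xy}(F)=\sum_{r=1}^k\frac1r\sum_{\zeta\in\Om_{k-r}}w(\zeta)\big(F(\zeta+r\de_x)-F(\zeta+r\de_y)\big)^2 .
\]
This is a multiple of the Dirichlet form of the harmonic process on one edge. Its weights do not depend on $x$ and $y$, so one-particle inequalities can be applied term by term. The same feature of the zero-range process was used in \cite{HS}.

\begin{lemma}\label{lem:T}
We have $C^{-1}W_{xy}\le T_{xy}\le C(\log N)W_{xy}$. In particular,
\begin{equation}\label{eq:T}
\sum_r\frac1r\sum_\zeta w(\zeta)\,\cD\big(F(\zeta+r\de_\cdot)\big)\le C(\log N)\,\cE(F).
\end{equation}
\end{lemma}
\begin{proof}
Fix the configuration outside $\{x,y\}$. Let $j=\eta_x+\eta_y$, and let $u_a$ be the value of $F$ at $\eta_x=a$. Up to a common factor, the contributions to $T_{xy}$ and $W_{xy}$ are
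\[
\sum_{a<b}\frac{w_aw_{j-b}}{b-a}(u_a-u_b)^2\qquad\text{and}\qquad\frac{j!}{(2\al)_j}\sum_{a<b}w_aw_{j-a}w_bw_{j-b}(u_a-u_b)^2.
\]
Both $b$ and $j-a$ are at least $b-a$, and one of them is at least $j/2$. Hence $(b-a)w_bw_{j-a}\le C(j+1)^{2\al-1}\le C(2\al)_j/j!$, which gives the lower bound. For the upper bound, subtract the mean of $u$ and use $(u_a-u_b)^2\le2u_a^2+2u_b^2$ with $\sum_{a<b}w_a/(b-a)\le Cw_b\log(b+2)$. Now \eqref{eq:T} follows from \eqref{eq:local}.
\end{proof}

Following Kim and Sau \cite{KS}, we view $F\in\cH_k$ as a family of one-particle functions $g=g^\xi=F(\xi+\de_\cdot)$, $\xi\in\Om_{k-1}$. Write $[\,\cdot\,]=\sum_\xi w(\xi)(\,\cdot\,)$. Then \eqref{eq:w} and \eqref{eq:T} give
\begin{equation}\label{eq:g}
k\|F\|^2=\Big[\sum_x(\al+\xi_x)g_x^2\Big],\qquad[\cD(g)]\le C(\log N)\cE(F).
\end{equation}
The condition $E^*F=0$ says that $\sum_x(\al+\xi_x)g_x=0$. Together with \eqref{eq:sob} it implies
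\begin{equation}\label{eq:g2}
\sum_x(\al+\xi_x)g_x^2\le\sum_x(\al+\xi_x)(g_x-\bar g)^2,\qquad\|g\|_\infty^2\le4\|g-\bar g\|_\infty^2\le CN^{-\be}\cD(g).
\end{equation}

\subsection{Low degrees}
\begin{prop}\label{prop:low}
For $k\le2R$ we have $\ga_k\ge k\big(1-(\log N)^{-2}\big)$.
\end{prop}
\begin{proof}
Let $k\ge1$ and let $F\in\cH_k$ have norm $1$. We may assume $\cE(F)\le k$, so that $[\cD(g)]\le Ck\log N$. Let $\cD^\xi$ be the part of $\cD$ coming from the edges that avoid the support of $\xi$. Keeping in $\cE$ only the edges that carry exactly one particle, we get $\cE(F)\ge\al[\cD^\xi(g)]$.

Put $a=N^{\be/(2D)}$. Let $\phi_j$ be the orthonormal eigenfunctions of the walk with eigenvalues $\la_j\in[1,a]$. Let $\tilde g=\sum_jt_j\phi_j$ be the projection of $g$ on their span. By \eqref{eq:g} and \eqref{eq:g2},
\begin{equation}\label{eq:low1}
k\le\al[\|\tilde g\|^2]+C(a^{-1}+kN^{-\be})\,k\log N .
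\end{equation}
The function $\psi=\sum_jt_j\phi_j/\la_j$ satisfies $\cD(g,\psi)=\|\tilde g\|^2\ge\cD(\psi)$. By Cauchy--Schwarz,
\[
(\cD-\cD^\xi)(\psi)\le\|g\|^2\sum_x\xi_xe_x,\qquad e_x=\sum_j\la_j^{-1}\sum_y\ka_{xy}\big(\phi_j(x)-\phi_j(y)\big)^2,
\]
and $\sum_xe_x\le Ca^D$ by Lemma \ref{lem:one}. Splitting $\cD(g,\psi)$ over the two kinds of edges gives
\[
\|\tilde g\|^2\le\tfrac12\cD^\xi(g)+\tfrac12\|\tilde g\|^2+\cD(g)^{1/2}\Big(\|g\|^2\sum_x\xi_xe_x\Big)^{1/2}.
\]
Using \eqref{eq:w} twice and then \eqref{eq:g2}, we find
\[
\al\Big[\|g\|^2\sum_x\xi_xe_x\Big]\le k\sum_{\eta\in\Om_k}w(\eta)F(\eta)^2\sum_x\eta_xe_x=k\Big[\sum_x(\al+\xi_x)e_xg_x^2\Big]\le Ck^3N^{-\be/2}\log N .
\]
Hence $\al[\|\tilde g\|^2]\le\cE(F)+Ck^2N^{-\be/4}\log N$. Insert this in \eqref{eq:low1} and use $k\le2N^{\be/8}$.
\end{proof}

\subsection{High degrees}
For large $k$ the weights $\al+\xi_x$ may be very uneven. We show that a function of low energy gives little weight to configurations with a large pile.

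\begin{prop}\label{prop:high}
For $R<k\le m$ we have $\ga_k\ge R^{\be/3}$.
\end{prop}
\begin{proof}
Let $F\in\cH_k$ have norm $1$, and let $\varrho=1+k/N$. For $K\ge8$ define
\[
U(K)=\sum_x\sum_{\eta:\,\eta_x>K\varrho}w(\eta)F(\eta)^2\le N .
\]
Let $K\geq 16$ and $\eta_x>K\varrho$. At least $N/2$ sites $y$ have $\eta_y\le2\varrho$. For integers $r\in[\eta_x/4,\eta_x/2]$ we have $w(\eta-r\de_x)\asymp w(\eta)$, and the sum of $1/r$ over this range is bounded below. Therefore
\[
U(K)\le\frac CN\sum_{r>K\varrho/4}\frac1r\sum_\zeta w(\zeta)\sum_{x:\,\zeta_x>K\varrho/2}\ \sum_{y:\,\zeta_y\le2\varrho}F(\zeta+r\de_x)^2 .
\]
Bound the square by $2(F(\zeta+r\de_x)-F(\zeta+r\de_y))^2+2F(\zeta+r\de_y)^2$. At most $2N/K$ sites $x$ occur for a given $\zeta$. By \eqref{eq:sob} and \eqref{eq:T}, the first term contributes at most $CK^{-\be}(\log N)\cE(F)$.

In the second term, fix $x$, $y$ and $\eta'=\zeta+r\de_y$, and sum over $i=\zeta_y\le2\varrho$. We have $w(\zeta)/w(\eta')=w_i/w_{i+r}$, with $rw_{i+r}\ge(K\varrho)^\al/C$ and $\sum_iw_i\le C\varrho^\al$. Thus
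\[
U(K)\le CK^{-\be}(\log N)\cE(F)+CK^{-\al}U(K/2).
\]
Take $K=R^{1/2}$. A bounded number of iterations gives $U(K)\le CK^{-\be}(\log N)\cE(F)+o(1)$.

In the identity of \eqref{eq:g}, the configurations with $\max_x\xi_x>K\varrho$ contribute at most $kU(K)$. For the others, \eqref{eq:g2} gives $\sum_x(\al+\xi_x)g_x^2\le CK\varrho\,\cD(g)$. Consequently
\[
1\le U(K)+CK\Big(\frac1k+\frac1N\Big)(\log N)\cE(F)\le o(1)+CR^{-\be/2}(\log N)\cE(F).\qedhere
\]
\end{proof}

\section{An entropy inequality}\label{sec:ent}
We use repeatedly that a probability measure $\mu$ whose atoms are at least $N^{-C}$ satisfies
\begin{equation}\label{eq:trivial}
\Var_\mu\sqrt h\le\Ent_\mu h\le C(\log N)\Var_\mu\sqrt h,\qquad h\ge0 .
\end{equation}
The first inequality holds for every $\mu$. For the second, see \cite[Appendix]{DS1}.

\subsection{P\'olya's urn and pairs of sites}
The next lemma is a discrete relative of Villani's argument for the Kac model \cite{Vi}, with sampling in place of the heat flow.

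\begin{lemma}\label{lem:urn}
Let $B\subset V$, $j\le m$ and $K\ge1$. Let $\mu$ be the probability measure proportional to $w$ on configurations of $j$ particles in $B$, and let $G_B=\{\max_{x\in B}\eta_x\le Kj/|B|\}$. Then for $f\ge0$,
\[
\Ent_\mu f\le\frac{CK\log^2N}{|B|}\sum_{x<y\text{ in }B}\mu\Big(\big(\sqrt f-\Theta_{xy}\sqrt f\big)^2\Big)+N^C\big(\mu(f1_{G_B^c})+e^{-K}\mu(f)\big).
\]
\end{lemma}
\begin{proof}
Assume $\mu(f)=1$. List the particles in uniformly random order, with positions $X_1,\dots,X_j$. Under $\mu$ this is P\'olya's urn: if $\xi$ is the configuration of the first $i$ particles, then $X_{i+1}$ has conditional law $a_i(x)=(\al+\xi_x)/(\al|B|+i)$. Let $b_i$ be its conditional law under $f\mu$, and let $\EE$ refer to $f\mu$. The chain rule gives
\[
\Ent_\mu f=\sum_{i<j}\EE\KL(b_i|a_i).
\]

Let $J_i^{xy}$ be $b_i(\{x,y\})$ times the relative entropy of $b_i$ to $a_i$, both conditioned on $\{x,y\}$. Use a prime for the image of a measure when $x$ and $y$ are identified. Then $J^{xy}_i=\KL(b_i|a_i)-\KL(b_i'|a_i')$. The measure $a_i'$ depends only on the image of $X_1,\dots,X_i$. By convexity and the chain rule for the image sequence, $\sum_i\EE\KL(b_i'|a_i')\ge\Ent_\mu\Theta_{xy}f$. Hence
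\begin{equation}\label{eq:J}
\sum_i\EE J_i^{xy}\le\Ent_\mu f-\Ent_\mu\Theta_{xy}f\le C(\log N)\,\mu\Big(\big(\sqrt f-\Theta_{xy}\sqrt f\big)^2\Big),
\end{equation}
where we applied \eqref{eq:trivial} to the conditional law of $(\eta_x,\eta_y)$. With $h=b_i/a_i$, the two halves of \eqref{eq:trivial} also give
\[
\begin{split}
\KL(b_i|a_i)&\le C(\log N)\sum_{x<y}a_i(x)a_i(y)\big(\sqrt{h_x}-\sqrt{h_y}\big)^2\\
&\le C(\log N)\sum_{x<y}\big(a_i(x)+a_i(y)\big)J^{xy}_i .
\end{split}
\]

Given $\eta\in G_B$, the variable $\xi_x$ is hypergeometric with mean at most $Ki/|B|$. It exceeds $K+2Ki/|B|$ with probability at most $e^{-K}$. So $\max_xa_i(x)\le CK/|B|$, except with probability $\mu(f1_{G_B^c})+Ne^{-K}$. On the exceptional event we use $\KL(b_i|a_i)\le C\log N$. Sum over $i$ and apply \eqref{eq:J}.
\end{proof}

\subsection{A random partition}
We now separate the entropy of block masses from the entropy inside blocks, as in the two-scale method \cite{GOVW}. For nonempty $S\subset V$ write $\eta(S)=\sum_{x\in S}\eta_x$ and $Y_S=(\eta(S)-\rho|S|)/(\si\sqrt{|S|})$.

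\begin{prop}\label{prop:ent}
Let $f=f_N$ be probability densities with respect to $\pi$. Suppose that for each fixed $l$, $\pi(fY_S^{2l})$ is bounded uniformly in $S$ and $N$. Then for every fixed $\ep>0$,
\[
\Ent_\pi f\le N^{-\ep/3}\,Z_m^{-1}\cE(\sqrt f)+N^{2D\ep}.
\]
\end{prop}
\begin{proof}
Put $s=N^{-\ep}$ and $K=N^{\ep/2}$. Let $\mathcal B$ be any partition of $V$. Given the block masses, $\pi$ is a product over the blocks. So $\Ent_\pi f$ is at most the relative entropy of the masses, plus the sum over $B\in\mathcal B$ of the mean conditional entropy given the configuration outside $B$.

For the masses, note that $\pi(\eta(B)=j_B\text{ for all }B)\ge\prod_B\nu(\eta(B)=j_B)$ when $\sum_Bj_B=m$. Stirling's formula gives
\[
-\log\nu(\eta(B)=j)\le C\log N+\al|B|\,I\big(j/(\al|B|)\big),
\]
where $I(\te)=I'(\te)=0$ and $I''(z)=1/(z(1+z))$. We have $I(z)\le2(z-\te)^2/\si^2$ for $z\ge\te/2$, and $I(z)\le I(0)=\log(1+\te)$ for $z<\te/2$. The right side is therefore at most $C(1+Y_B^2)\log N$. So the masses have relative entropy at most $C|\mathcal B|\log N$.

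By the moment assumption, with $f\pi$-probability $1-O(N^{-l})$ for every $l$, we have $|Y_S|\le K^{1/3}$ for all blocks and all singletons $S$. On this event every $G_B$ holds. Indeed, $G_B$ is automatic if $|B|\le K$, and otherwise $\eta(B)\ge\rho|B|/2$ and $\eta_x\le C\rho K^{1/3}$. Lemmas \ref{lem:urn} and \ref{lem:T} now give, uniformly in $\mathcal B$,
\begin{equation}\label{eq:part}
\Ent_\pi f\le\frac{CK\log^2N}{Z_m}\sum_{B\in\mathcal B}\frac1{|B|}\sum_{x<y\text{ in }B}T_{xy}(\sqrt f)+C|\mathcal B|\log N .
\end{equation}

We choose $\mathcal B$ by rejection sampling. Let $(z_i,u_i)$, $i\ge1$, be independent and uniform on $V\times[0,C_0s^{-D}]$. Let $i(x)$ be the first index with $u_i\le Np_s(x,z_i)$, and let the blocks be the level sets of $i(\cdot)$. By \eqref{eq:H}, the site $z_{i(x)}$ has law $p_s(x,\cdot)$, and $i(x)$ is geometric with mean $C_0s^{-D}$. Thus $\EE|\mathcal B|\le Cs^{-D}\log N$, and for every $g$,
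\[
\EE\sum_{B}\frac1{|B|}\sum_{x<y\text{ in }B}(g_x-g_y)^2\le\EE\sum_x\big(g_x-g_{z_{i(x)}}\big)^2=\sum_{x,z}p_s(x,z)(g_x-g_z)^2\le2s\cD(g).
\]
Average \eqref{eq:part} over $\mathcal B$ and use \eqref{eq:T}. This gives
\[
\Ent_\pi f\le CKs(\log N)^3Z_m^{-1}\cE(\sqrt f)+Cs^{-D}\log^2N .\qedhere
\]
\end{proof}

\section{Cutoff for the particle processes}\label{sec:part}
Let $f_t=f_t^{\eta^0}$ be the density with respect to $\pi$, at time $t$, of the process started from $\eta^0\in\Om_m$. In \S\ref{ssec:red} and \S\ref{ssec:hermite} we assume, for a fixed $K_0$, that
\begin{equation}\label{eq:spread}
\sum_x(\eta^0_x/\rho)^4\le K_0N,\qquad\big|t-\tfrac12\log N\big|\le K_0 .
\end{equation}
All estimates there are uniform in such $\eta^0$ and $t$.

\subsection{Reduction to polynomials}\label{ssec:red}
\begin{lemma}\label{lem:lowdeg}
For $k\le2R$ we have $\|\Pi_kf_t\|_{L^2(\pi)}\le C2^{-k}$. Hence $\pi(f_tP)\le C\|P\|_{L^2(\pi)}$ for all polynomials $P$ of degree at most $2R$.
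\end{lemma}
\begin{proof}
By Lemma \ref{lem:meixner}(1), every $F\in\cH_k$ satisfies the duality relation
\begin{equation}\label{eq:dual}
\pi(f_t\,\La F)=\langle e^{tL}F,M_k^{\eta^0}\rangle .
\end{equation}
So Proposition \ref{prop:low} gives $\|\Pi_kf_t\|_{L^2(\pi)}^2\le2(C/N)^k\|M_k^{\eta^0}\|^2$. Apply Lemma \ref{lem:meixner}(3) with $z=4C/N$.
\end{proof}

\begin{prop}\label{prop:L1}
We have $\|f_t-\Pi_{\le R}f_t\|_{L^1(\pi)}\to0$. In particular, the densities $f_t$ are uniformly integrable.
\end{prop}
\begin{proof}
By Lemma \ref{lem:meixner}(2) and Proposition \ref{prop:low}, there is a constant $s\ge1$ such that $\Pi_{\le R}e^{sL}$ has norm at most $C$ from $L^2(\pi)$ to $L^4(\pi)$. After increasing $K_0$, Lemma \ref{lem:lowdeg} applies at all times $u\in[t-s-1,t-s]$.

The moments of $Y_S$ under $\nu$ are bounded, as $Y_S$ is a normalized sum of independent variables with exponential tails. By Lemmas \ref{lem:meixner}(4) and \ref{lem:lowdeg}, they are also bounded under $f_u\pi$. So Proposition \ref{prop:ent} applies, and $H(u)=\Ent_\pi f_u$ satisfies
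\[
H'(u)\le-4Z_m^{-1}\cE(\sqrt{f_u})\le-4N^{\ep/3}\big(H(u)-N^{2D\ep}\big).
\]
Since $H\le\log(1/\min\pi)\le N^C$ and $\ep$ is arbitrary, $H(t-s)\le N^{o(1)}$.

Write $f=f_{t-s}=f'+f''$, where $f'=f\,1\{\log f\le R^{\be/4}\}$. Then
\[
\pi(f'')\le(H(t-s)+1)R^{-\be/4}\to0 .
\]
Let $|\varphi|\le1$ and $P=\Pi_{\le R}e^{sL}\varphi$. By reversibility,
\[
\pi\big((f_t-\Pi_{\le R}f_t)\varphi\big)=\pi\big(f'(e^{sL}\varphi-P)\big)+\pi\big(f''e^{sL}\varphi\big)-\pi(f''P).
\]
In absolute value, the first term is at most $\exp(R^{\be/4}-sR^{\be/3})$ by Proposition \ref{prop:high}. The second is at most $\pi(f'')$, and the third is at most $\pi(f'')^{1/2}\pi(fP^2)^{1/2}$. Since $P^2$ has degree at most $2R$, Lemma \ref{lem:lowdeg} gives $\pi(fP^2)\le C\|P\|_{L^4(\pi)}^2\le C$. All three terms therefore tend to zero, uniformly in $\varphi$.
\end{proof}

\subsection{Hermite polynomials and the limiting density}\label{ssec:hermite}
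Let $k$ be fixed; constants may now depend on it. Independent random walkers on $\Om_k$ are reversible for the weight $\al^k/\prod_x\xi_x!$. Let $\langle\cdot,\cdot\rangle_0$ and $\cE_0$ be the corresponding inner product and Dirichlet form. This weight is comparable to $w$, and equals $w$ if no two particles share a site.

Both $\cE$ and $\cE_0$ are sums indexed by an edge and the configuration outside it. Corresponding summands are comparable, since they come from finitely many nonnegative forms with the same kernels. They are equal unless two particles lie on the edge or share another site. In particular $\cE\asymp\cE_0$. For $g^{[k]}(\xi)=\prod_xg_x^{\xi_x}$ and $k\ge2$, Cauchy--Schwarz on the exceptional terms gives
\begin{equation}\label{eq:coll}
\begin{split}
|\langle F,g^{[k]}\rangle-\langle F,g^{[k]}\rangle_0|&\le C\|F\|\,\|g\|_\infty\|g\|^{k-1},\\
|\cE(F,g^{[k]})-\cE_0(F,g^{[k]})|&\le C\cE(F)^{1/2}\cD(g)^{1/2}\|g\|_\infty\|g\|^{k-2}.
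\end{split}
\end{equation}

Define functions on $V$ by
\[
g_s=\sqrt c\;Q_s\big(\eta^0/\rho-1\big),\qquad b=g_t .
\]
By \eqref{eq:spread} and \eqref{eq:sup}, for all $s>0$,
\[
\|g_s\|\le CN^{1/2}e^{-s},\quad\|g_s\|_\infty\le CN^{1/4}e^{-s},\quad\cD(g_s)^{1/2}\le C(1+s^{-1/2})N^{1/2}e^{-s}.
\]
Moreover $\bar b=0$, $\|b\|_\infty\le CN^{-1/2}$ and $\cD(b)\le C$.

\begin{lemma}\label{lem:fixed}
For fixed $k$ we have $\|\Pi_kf_t-\La b^{[k]}\|_{L^2(\pi)}\to0$.
\end{lemma}
\begin{proof}
We claim that, uniformly over unit vectors $F\in\cH_k$,
\begin{equation}\label{eq:claim}
\langle e^{tL}F,M_k^{\eta^0}\rangle=\langle F,b^{[k]}\rangle+o(1).
\end{equation}
Since $M_1^{\eta^0}=g_0^{[1]}$, this is exact for $k\le1$. Let $k\ge2$ and $F_u=e^{uL}F$. For $0<u\le t$, Proposition \ref{prop:low} gives
\[
\|F_u\|\le Ce^{-ku},\qquad\|LF_u\|+\cE(F_u)^{1/2}\le C(1+u^{-1})e^{-ku}.
\]

Put $\psi(s)=\langle F_{t-s},g_s^{[k]}\rangle_0$. The functions $M_k^{\eta^0}$ and $g_0^{[k]}$ agree where no two particles share a site. By \eqref{eq:qbound} and \eqref{eq:spread}, both have norm $o(N^{k/2})$ on the remaining set. So the left side of \eqref{eq:claim} is $\psi(0)+o(1)$. The function $G=g_s^{[k]}$ evolves by the semigroup of independent walkers, hence
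\[
\psi'(s)=\big(\langle LF_{t-s},G\rangle-\langle LF_{t-s},G\rangle_0\big)+\big(\cE(F_{t-s},G)-\cE_0(F_{t-s},G)\big).
\]
By \eqref{eq:coll}, $|\psi'(s)|\le CN^{-1/4}(1+s^{-1/2})(1+(t-s)^{-1})$. Integrating gives $\psi(0)=\psi(t-1/N)+o(1)$. Now $\|g_{t-1/N}-b\|\to0$, and $\|e^{L/N}b^{[k]}-b^{[k]}\|^2\le\cE(b^{[k]})/N\to0$. Another application of \eqref{eq:coll} proves \eqref{eq:claim}.

Let $G'$ be the projection of $b^{[k]}$ on $\cH_k$. By \eqref{eq:dual}, \eqref{eq:claim} and Lemma \ref{lem:meixner}(1), $\Pi_kf_t-\La G'\to0$ in $L^2(\pi)$. As $\bar b=0$, the function $E^*b^{[k]}(\xi)=b^{[k-1]}(\xi)\sum_x\xi_xb_x$ has bounded norm. Since $E^*E\ge A$, we obtain $\|b^{[k]}-G'\|^2\le C/A$. Lemma \ref{lem:meixner}(4) and unitarity of $\La$ finish the proof.
\end{proof}

\begin{prop}\label{prop:profile}
Let $X(\eta)=\si^{-1}\sum_xb_x\eta_x$ and $v=\al\|b\|^2$. Then $f_t-e^{X-v/2}\to0$ in $\pi$-probability, and
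\[
\|f_t\pi-\pi\|_{\mathrm{TV}}=\erf\sqrt{v/8}+o(1).
\]
\end{prop}
\begin{proof}
Expand the logarithm of \eqref{eq:gen}, using $\bar b=0$ and $\|b\|_\infty\le CN^{-1/2}$. For bounded complex $z$,
\[
\sum_kz^k\La b^{[k]}=\exp\bigg(zX-z^2\sum_xb_x^2\Big(\eta_x\Big(\frac{\sqrt c}\si+\frac1{2\si^2}\Big)-\frac{\al c}2\Big)+O(N^{-1/2})\bigg).
\]
By Lemma \ref{lem:meixner}(4), $\si^{-1}\sum_xb_x^2(\eta_x-\rho)\to0$ in $L^2(\pi)$. With $\eta_x$ replaced by $\rho$, the coefficient of $-z^2$ is exactly $v/2$. By Cauchy's formula, $\La b^{[k]}$ is therefore close in probability to the coefficient of $z^k$ in $e^{zX-z^2v/2}$, which is a Hermite polynomial in $X$. The variable $X$ is bounded in $L^2(\pi)$. The first claim now follows from Lemmas \ref{lem:lowdeg} and \ref{lem:fixed} and Proposition \ref{prop:L1}.

The measure $\pi$ is exchangeable. By Lemma \ref{lem:meixner}(4), $\sum_x(\eta_x-\rho)^2/(N\si^2)\to\al$ and $\max_x\eta_x^2/(N\si^2)\to0$ in probability. Condition on the multiset of occupation numbers and apply the combinatorial central limit theorem \cite{Ho}. Along any subsequence on which $v$ converges, $X$ converges in law to a centered Gaussian with the limiting variance. By bounded convergence, with $Z$ standard Gaussian,
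\[
\|f_t\pi-\pi\|_{\mathrm{TV}}=\pi\big((1-f_t)_+\big)=\EE\big(1-e^{\sqrt vZ-v/2}\big)_++o(1)=\erf\sqrt{v/8}+o(1).\qedhere
\]
\end{proof}

\subsection{Arbitrary initial configurations}
It remains to remove the first condition in \eqref{eq:spread}.

\begin{lemma}\label{lem:burn}
For fixed $\ep>0$ and any initial configuration, $\EE\sum_x(\eta_x(\ep)/\rho)^4\le C_\ep N$.
\end{lemma}
\begin{proof}
Let $1\le k\le4$. By \eqref{eq:H}, the transition density of $k$ independent walkers, relative to equilibrium, is at most $Cs^{-Dk}$ for $s\le1$. For a reversible Markov semigroup, such a bound is equivalent up to constants to the Nash inequality
\[
\|F\|_2^{2+2/(Dk)}\le C\big(\mathsf e(F)+\|F\|_2^2\big)\|F\|_1^{2/(Dk)},
\]
where the norms and the Dirichlet form $\mathsf e$ refer to the equilibrium law \cite[Theorem 2.1]{CKS}. Our weights and forms are comparable to those of independent walkers, so the same bound holds for $L$ on $\Om_k$. For $F=1_{\{k\de_x\}}$ this gives $e^{\ep L}F\le C_\ep N^{-k}$. Hence
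\[
\EE\binom{\eta_x(\ep)}k=P_{e^{\ep L}F}(\eta(0))\le C_\ep N^{-k}\binom mk\le C_\ep\rho^k.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:particles}
Let $\al>0$. Every $\su(1,1)$ particle process satisfies \eqref{eq:main} with $c=\rho/(\al+\rho)$, provided the graphs satisfy \eqref{eq:H} and the particle number satisfies \eqref{eq:m}. For each $\ep\in(0,1)$, the first time at which $d(t)\le\ep$ is
\[
\frac{\log N}{2\la}+O\Big(\frac1\la\Big).
\]
This applies in particular to SIP, discrete KMP and the harmonic process.
\end{theorem}
\begin{proof}
We have $v(t)=\al c\max_x\|Q_t(N\de_x-1)\|^2$. For $t\ge1$ this gives $v(t)\asymp Ne^{-2t}$: the upper bound comes from \eqref{eq:H}, and the lower bound from averaging over $x$. Both $d$ and $v$ decrease, so it is enough to consider $t=\frac12\log N+O(1)$. At such times the eigenvalues above $2$ contribute $o(1)$ to $v$. Therefore
\begin{equation}\label{eq:vcont}
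v(t)\le v(t-\ep)\le e^{4\ep}v(t)+o(1),\qquad0<\ep\le1.
\end{equation}

For the upper bound, run the process for time $\ep$. By Lemma \ref{lem:burn}, the resulting configuration satisfies \eqref{eq:spread} with probability at least $1-C_\ep/K_0$. Any $\eta/\rho-1$ is a convex combination of the functions $N\de_x-1$. So the Markov property and Proposition \ref{prop:profile} give
\[
d(t)\le\erf\sqrt{v(t-\ep)/8}+C_\ep/K_0+o(1).
\]
Let $N\to\infty$, then $K_0\to\infty$, and then $\ep\to0$.

For the lower bound, let $x$ attain the maximum in $v(t+\ep)$. Let $\eta^0$ consist of $m$ independent particles with law $p_\ep(x,\cdot)\le C_\ep/N$. Then \eqref{eq:spread} holds with probability at least $1-C_\ep/K_0$. The function $b$ is an average of $m$ independent vectors of bounded norm, and $\al\|\EE b\|^2=v(t+\ep)$. Thus $\|b-\EE b\|\le m^{-1/4}$ with probability $1-o(1)$.

By Proposition \ref{prop:profile}, the densities $f_t^{\eta^0}$ of the configurations with these two properties are all close in probability to one function. By uniform integrability they are within $o(1)$ of each other in $L^1(\pi)$. The distance to equilibrium from this multinomial initial law is therefore at least
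\[
\erf\sqrt{v(t+\ep)/8}-2C_\ep/K_0-o(1).
\]
Take limits as before, using \eqref{eq:vcont}.
\end{proof}

\section{Cutoff for the energy processes}\label{sec:energy}
The state space is now the simplex $\{z\in[0,1]^V:\sum_xz_x=1\}$, and the stationary law is Dirichlet$(\al,\dots,\al)$. The generator of BEP is
\[
L^{\mathrm{BEP}}=\sum_{x<y}\ka_{xy}\Big(\frac{z_xz_y}\al(\partial_x-\partial_y)^2-(z_x-z_y)(\partial_x-\partial_y)\Big).
\]
For this process we also assume $\max\ka_{xy}\le\la N^C$, which is automatic for unit conductances. In KMP each edge rings at rate $2\ka_{xy}$. The pair $(z_x,z_y)$ is then replaced by $(z_x+z_y)(U,1-U)$, with $U$ an independent Beta$(\al,\al)$ variable.

The classical duality function $\prod_xz_x^{\xi_x}/(\al)_{\xi_x}$ of \cite{GKRV} has the following meaning. A multinomial sample of $m$ particles from $z(t)$ has the law at time $t$ of SIP, or of discrete KMP, started from a multinomial sample of $z(0)$. A sample from the Dirichlet law has law $\pi_m$. Samples of polynomial size determine $z$ to polynomial accuracy, and the next lemma shows that this is enough.

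\begin{lemma}\label{lem:smooth}
Let $\tau=N^{-\be/2}$, and let $P_\tau$ be the transition kernel of BEP or KMP. There is a constant $l$ with the following property. If $z$ has the Dirichlet law and $z'$ is any random point of the simplex on the same probability space, then
\[
\EE\Big(1\{\|z-z'\|_1\le N^{-l}\}\,\|P_\tau(z,\cdot)-P_\tau(z',\cdot)\|_{\mathrm{TV}}\Big)\to0 .
\]
\end{lemma}
\begin{proof}
Put $r=N^{-1-2/\al}$. Under the Dirichlet law, the event $z_x<r$ has probability $O(N^{-2})$.

Consider BEP first. We may assume $\min_xz_x\ge r$. Work in the hyperplane containing the simplex, on the ball of radius $r/2$ around $z$. There the eigenvalues of the diffusion matrix lie in $[N^{-C},N^C]$. Its square root, the drift, and their first derivatives are bounded by $N^C$. Modify the coefficients outside the ball of radius $r/4$ so that such bounds hold on the whole hyperplane.

Let $s=N^{-C'}\le\tau$ with $C'$ large. Started within $r/8$ of $z$, the process leaves the ball of radius $r/4$ before time $s$ with probability $o(1)$. By Gronwall's inequality, the derivative of the modified flow in a unit direction has second moment at most $2$ up to time $s$. The Bismut--Elworthy--Li formula \cite{EL} then gives $\|\nabla\tilde P_s\varphi\|_\infty\le N^Cs^{-1/2}\|\varphi\|_\infty$ for the modified semigroup. For large $l$ this proves the claim at time $s$, and hence at time $\tau$.

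For KMP we use the coupling of Smith \cite{Sm}. Applying \eqref{eq:sob} to $1_S-|S|/N$ with $|S|\le N/2$ shows that every cut has conductance at least $N^\be/C$. While the edges that have rung form $j\ge2$ components, two components thus merge at rate at least $jN^\be/C$. So with probability $1-o(1)$, the edges $e_1,\dots,e_T$ that ring before time $\tau$ connect $V$. Condition on this sequence.

Let $\mathcal S_i$ be the partition of $V$ into the components of $\{e_{i+1},\dots,e_T\}$, and let $\Delta^i$ be the difference of the two copies after $i$ rings. We maintain
\begin{equation}\label{eq:inv}
\sum_{x\in S}\Delta^i_x=0,\qquad\sum_{x\in S}|\Delta^i_x|\le N^{-l},\qquad S\in\mathcal S_i .
\end{equation}
This holds for $i=0$. For $i=T$ it says that the copies have met.

If $\mathcal S_i=\mathcal S_{i-1}$, use the same $U$ in both copies, which preserves \eqref{eq:inv}. At each of the other $N-1$ rings, a part $S$ splits into $S_x\ni x$ and $S_y\ni y$, where $e_i=\{x,y\}$. We then want the variable $U'$ of the second copy to make the sum of $\Delta^i$ over $S_x$ vanish. If it does, the $\ell^1$ norm of $\Delta^i$ on $S_x$ is twice the larger of the positive and negative masses of $\Delta^{i-1}$ on $S_x\setminus\{x\}$. This is at most the $\ell^1$ norm of $\Delta^{i-1}$ on $S$. The same holds for $S_y$, so \eqref{eq:inv} is preserved.

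The required $U'$ is an affine function of $U$. It is within $CN^{-l}/r$ of the identity on $[0,1]$ if the first copy has $z_x\ge r$. That copy is stationary given the edge sequence, so this condition fails at one of the $N-1$ rings with probability $O(1/N)$. An affine map within $\de$ of the identity changes Beta$(\al,\al)$ by at most $C\de^{\min(\al,1)}$ in total variation. For large $l$, maximal couplings therefore succeed at all these rings with probability $1-o(1)$.
\end{proof}

\begin{theorem}\label{thm:energy}
Let $\al>0$, and let the graphs satisfy \eqref{eq:H}. Then KMP satisfies \eqref{eq:main} with $c=1$. The same holds for BEP if $\max\ka_{xy}\le\la N^C$.
\end{theorem}
\begin{proof}
Take $m=N^{2l+3}$, so that $\rho/(\al+\rho)\to1$. Let $d_m$ be the worst-case distance for the corresponding particle process. Again it is enough to consider $t=\frac12\log N+O(1)$.

Sampling does not increase total variation. The lower bound in Theorem \ref{thm:particles} was obtained from a multinomial sample of the point $p_\ep(x,\cdot)$ of the simplex. It therefore holds for the energy process started there.

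For the upper bound, let $z'$ be the energy process at time $t$ from any initial state, and let $z$ be stationary. Couple them so that their samples agree with probability at least $1-d_m(t)$. With probability $1-o(1)$, each sample divided by $m$ is within $N^{-l}/2$ in $\ell^1$ of the point from which it was drawn. Lemma \ref{lem:smooth} gives $d(t+\tau)\le d_m(t)+o(1)$. Now apply Theorem \ref{thm:particles} and \eqref{eq:vcont}.
\end{proof}

\begin{remark}
On the torus $(\Z/n\Z)^{\mathsf d}$ with unit conductances, $\la=2-2\cos(2\pi/n)$ has multiplicity $2\mathsf d$. If $c$ is fixed, both theorems give
\[
\lim_{n\to\infty}d\Big(\frac{\frac{\mathsf d}2\log n+s}\la\Big)=\erf\Big(\tfrac12\sqrt{\mathsf d\al c}\;e^{-s}\Big),\qquad s\in\mathbb R .
\]
On the segment with $n$ sites the same formula holds with $\mathsf d=1$ and $\la=2-2\cos(\pi/n)$. This extends the cutoff of \cite{CLL} to $0<\al<1$, and determines its window and profile for all $\al$.
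\end{remark}

\begin{remark}
In Kac's walk on the unit sphere with collisions along the edges, a pair of velocities is rotated by a uniform angle at rate $2\ka_{xy}$. The squared velocities form KMP with $\al=\frac12$. Once every site has collided, the signs are uniform and independent of the squares. So \eqref{eq:main} holds for this walk with $\al c=\frac12$. The complete graph does not satisfy \eqref{eq:H}, and there a different mechanism governs the cutoff \cite{JM}.
\end{remark}

\end{document}
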